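\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Prop}[Th]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Not}[Th]{Notation}
\newtheorem{Rem}[Th]{Remark}
\newtheorem{Ex}[Th]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cY}{\mathcal{Y}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Ext}{Ext}

\title[Rationally connected fibrations and derived equivalences]
{Maximal rationally connected fibrations and derived equivalences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By a theorem of Kawamata, two complex projective $n$-folds with equivalent
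derived categories are $K$-equivalent if the canonical or the anticanonical
class is big. On a uniruled manifold neither class need even be
pseudoeffective. We show, with no positivity assumption, that derived
equivalent manifolds are fibered over a common base by derived equivalent
Calabi-Yau manifolds, compatibly with their canonical classes. In particular
they are $K$-equivalent as soon as $K_X^n\neq0$. We deduce that the fundamental
group is a derived invariant modulo a virtually abelian normal subgroup, and
that rational connectedness is a derived invariant if $c_1(X)^{n-1}\neq0$ or
$n\leq3$.
\end{abstract}

\maketitle

\section{Introduction}

The birational study of a complex projective manifold $X$ begins with its
maximal rationally connected fibration $X\dashrightarrow R(X)$. Its general
fibers are rationally connected (\cite{C92}, \cite{KMM}) and its base is not
uniruled (\cite{GHS}). It is natural to ask which linear data attached to $X$
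remember this fibration.

The canonical class tells whether it is trivial: by \cite{BDPP}, $X$ is
uniruled exactly when $K_X$ is negative on some movable curve. The tangent
bundle determines it completely, since Sol\'a Conde and Toma found it among the
terms of the Harder-Narasimhan filtration of $T_X$ for a suitable movable class
(\cite{ST}).

Much less is known about the bounded derived category $D^b(X)$ of coherent
sheaves. It determines $X$ when $K_X$ or $-K_X$ is ample (\cite{BO}), and it
determines $X$ up to $K$-equivalence when one of them is big (\cite{Ka}). When
the Kodaira dimension is positive, derived equivalences respect the Iitaka
fibration (\cite{To}, see also \cite{LO}). These results depend on sections of
multiples of $\pm K_X$. However, as the example in \cite[\S3.3]{ST} shows,
already on a rational surface $K_X$ may take both signs on movable curves, and
then there are no such sections. In dimension two this difficulty is overcome
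by intersection theory on the supports of the transforms of points, which
produces either an isomorphism or an elliptic fibration when $K_X\not\equiv0$
(\cite{BM}, \cite{Ka}, see also \cite{U17}).

Here we treat all manifolds at once. Instead of a linear system, we apply to
the support of the Fourier-Mukai kernel the quotient construction that
underlies the maximal rationally connected fibration. By a \emph{Calabi-Yau
fibration} of $X$ we mean a smooth proper morphism from a dense Zariski open
subset of $X$ onto a smooth variety, whose fibers are connected and have
numerically trivial canonical class. The fibers are allowed to be points.

\begin{Th}\label{th:main}
Let $X$ and $Y$ be complex projective manifolds of dimension $n$ with
$D^b(X)\simeq D^b(Y)$. There exist Calabi-Yau fibrations $f:X^0\to B$ of $X$
and $g:Y^0\to B$ of $Y$, over the same base and of relative dimension
$d\geq0$, such that:
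\begin{enumerate}
\item the pull-backs of $K_X$ and $K_Y$ to the closure $W\subset X\times Y$ of
$X^0\times_BY^0$ are numerically equivalent;
\item $c_1(X)^{n-d+1}=0$ in $H^*(X,\Q)$;
\item for every field $K\supset\C$ and every $K$-point of $B$, the fibers
$X_K$ and $Y_K$ have $K$-linearly equivalent derived categories.
\end{enumerate}
\end{Th}

Thus the positivity required in Kawamata's theorem may be replaced by the
nonvanishing of a single Chern number.

\begin{Cor}\label{cor:K}
If $D^b(X)\simeq D^b(Y)$ and $K_X^n\neq0$, then $X$ and $Y$ are
$K$-equivalent. In particular they are birational and have the same Hodge
numbers. The same conclusion holds if $X$ has no Calabi-Yau fibration of
positive relative dimension.
\end{Cor}

For the maximal rationally connected fibration we obtain the following.

\begin{Th}\label{th:mrc}
Let $X$ and $Y$ be as in Theorem \ref{th:main}.
\begin{enumerate}
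\item $X$ is uniruled if and only if $Y$ is.
\item There are virtually abelian normal subgroups $N_X\subset\pi_1(X)$ and
$N_Y\subset\pi_1(Y)$ with $\pi_1(X)/N_X\cong\pi_1(Y)/N_Y$.
\item A variety of general type is rationally dominated by a finite \'etale
cover of $X$ if and only if it is rationally dominated by one of $Y$.
\item If $c_1(X)^{n-1}\neq0$, then $R(X)$ and $R(Y)$ rationally dominate each
other. Hence they have the same dimension and the same plurigenera.
\item If $c_1(X)^{n-1}\neq0$ or $n\leq3$, then $X$ is rationally connected if
and only if $Y$ is.
\end{enumerate}
\end{Th}

The subgroups in (2) cannot be omitted, because the fundamental group itself
is not a derived invariant (\cite{Sch}). Assertion (1) also follows from the
derived invariance of the Kodaira dimension and the nonvanishing theorem of the
recent preprint \cite{OAI}, which we do not use. Other invariants of $R(X)$
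known to be preserved are the numbers of holomorphic one-forms (\cite{PS}) and
two-forms (\cite{Ab}). We do not prove that rational connectedness is always a
derived invariant: the case $n\geq4$, $c_1(X)^{n-1}=0$ remains open.

\section{Preliminaries}

Manifolds are connected, and equivalences are exact and $\C$-linear. In this
section we collect the facts we need on Fourier-Mukai kernels and on quotients
by chains of subvarieties. We refer to \cite{Hu} and \cite{Kol} for background.

\begin{Def}
Two projective manifolds are \emph{$K$-equivalent} if a third one admits
birational morphisms onto both of them with the same relative canonical
divisor.
\end{Def}

\begin{Rem}\label{rem:basic}
A dominant rational map from $X$ to a variety which is not uniruled factors
through $R(X)$. By \cite{GHS}, a dominant map $X\dashrightarrow Y$ therefore
induces a dominant map $R(X)\dashrightarrow R(Y)$.

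A projective manifold $F$ with $K_F\equiv0$ has torsion canonical bundle and
virtually abelian fundamental group (\cite{Be}). It does not dominate any
positive dimensional variety of general type, by the additivity of the Kodaira
dimension over such a base (\cite{Vi}).
\end{Rem}

\begin{Not}\label{not}
From now on we fix an equivalence $\Phi:D^b(X)\to D^b(Y)$. By Orlov's theorem
it is given by a kernel $\cP\in D^b(X\times Y)$, unique up to isomorphism. We
denote by $Z\subset X\times Y$ the support of $\cP$, with its reduced
structure, and by $p$ and $q$ the projections to $X$ and $Y$. For $x\in X$ and
$y\in Y$ we write $Z_x\subset Y$ and $Z^y\subset X$ for the fibers of $Z$.
\end{Not}

The next lemma is standard, see \cite{Ka} and \cite[Ch.~6]{Hu}.

\begin{Lem}\label{lem:supp}
All the sets $Z_x$ and $Z^y$ are nonempty and connected. For every morphism
$h:C\to Z$ from a smooth connected projective curve,
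$\deg h^*p^*K_X=\deg h^*q^*K_Y$.
\end{Lem}

\begin{proof}
The set $Z_x$ is the support of $\Phi(\cO_x)$. The endomorphism ring of this
object is $\C$, so its support is nonempty and connected. The two adjoints of
$\Phi$ have kernels $\cP^\vee\otimes p^*\omega_X[n]$ and
$\cP^\vee\otimes q^*\omega_Y[n]$, and both are inverse to $\Phi$. These kernels
have support $Z$, which gives the assertion for $Z^y$. They are isomorphic, so
$\cP\otimes p^*\omega_X\cong\cP\otimes q^*\omega_Y$.

The derived pull-back $Lh^*\cP$ has support $C$, hence one of its cohomology
sheaves $\mathcal H$ has positive rank. Comparing degrees in
$\mathcal H\otimes h^*p^*\omega_X\cong\mathcal H\otimes h^*q^*\omega_Y$ gives
the last assertion.
\end{proof}

The point of our argument is that this equality of degrees survives when the
correspondence $Z$ is composed with its transpose.

\begin{Def}
For $k\geq1$ let $T_k\subset(X\times Y)^k$ be the closed set of sequences
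$(x_1,y_1,\dots,x_k,y_k)$ such that all the pairs $(x_i,y_i)$ and
$(x_{i+1},y_i)$ lie in $Z$. We denote by $Z_k\subset X\times Y$ the image of
$T_k$ under the projection to $(x_1,y_k)$. It is a closed subset.
\end{Def}

\begin{Lem}\label{lem:chain}
For every $k$, the class $p^*K_X-q^*K_Y$ is numerically trivial on $Z_k$.
\end{Lem}

\begin{proof}
Let $D\subset Z_k$ be an irreducible curve. As $T_k\to Z_k$ is projective and
surjective, there is a smooth connected projective curve $C$ with a morphism
$(x_1,y_1,\dots,x_k,y_k):C\to T_k$ such that $(x_1,y_k)$ maps $C$ onto $D$.
Lemma \ref{lem:supp} applies to each pair of consecutive coordinates, whether
it is constant or not. Thus
\[
\deg x_1^*K_X=\deg y_1^*K_Y=\deg x_2^*K_X=\dots=\deg y_k^*K_Y,
\]
and $(p^*K_X-q^*K_Y)\cdot D=0$.
\end{proof}

We will use the quotient theorem of Campana and Koll\'ar in the following form
(\cite{C81}, \cite[IV.4.16]{Kol}; see also \cite[Ch.~5]{De}).

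\begin{Th}\label{th:quot}
Let $X$ be a normal projective variety, $V$ a projective variety and
$U\subset X\times V$ a closed subset whose fibers over $V$ are connected and
cover $X$. Call two points of $X$ equivalent if they are joined by a finite
chain of such fibers. Then there is a dense open subset $X^0\subset X$ and a
proper surjective morphism $X^0\to B$, every fiber of which is an equivalence
class.
\end{Th}

Finally we recall a theorem of Esnault, Levine and Wittenberg (\cite{ELW}).
For its relation with derived equivalences, compare \cite{HT}.

\begin{Th}\label{th:ELW}
Let $V$ be a smooth proper variety over $\C((t))$. The greatest common divisor
of the degrees of the closed points of $V$ divides $\chi(V,E)$ for every
coherent sheaf $E$ on $V$.
\end{Th}

\section{Derived equivalences and Calabi-Yau fibrations}

We first prove Theorem \ref{th:main} and Corollary \ref{cor:K}. Then we deduce
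Theorem \ref{th:mrc}, leaving the case of threefolds for the end.

\subsection{The common base}

\begin{Prop}\label{prop:base}
There are dense open subsets $X^0\subset X$ and $Y^0\subset Y$, and smooth
proper morphisms $f:X^0\to B$ and $g:Y^0\to B$ with connected fibers onto a
smooth affine variety, such that
\begin{equation}\label{eq:supp}
Z\cap(X^0\times Y)=Z\cap(X\times Y^0)\subset X^0\times_BY^0 .
\end{equation}
Moreover $X^0\times_BY^0\subset Z_k$ for some $k$.
\end{Prop}

\begin{proof}
By Lemma \ref{lem:supp} we may apply Theorem \ref{th:quot} to the family
$(Z^y)_{y\in Y}$. We get a proper morphism $f:X^0\to B$ whose fibers are
equivalence classes, and in particular are connected.

If $Z^y$ meets $X^0$, it lies in a single fiber of $f$. Let $Y^0$ be the set of
these points $y$, and put $g(y):=f(Z^y)$. The complement of $Y^0$ is
$q\big(Z\cap p^{-1}(X\setminus X^0)\big)$, so $Y^0$ is open and nonempty, and
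\eqref{eq:supp} holds. The set $Z^0:=Z\cap(X^0\times Y^0)$ is proper and
surjective over both $X^0$ and $Y^0$.

The graph of $g$ is the image of the proper morphism
$(q,fp):Z^0\to Y^0\times B$. It is therefore closed, and it maps properly and
bijectively to $Y^0$. Since $Y^0$ is normal and the characteristic is zero,
this projection is an isomorphism from the reduced graph, so $g$ is a
morphism. It is proper because $gq=fp$ is proper on $Z^0$ and $q$ is
surjective. Its fiber over $b$ is $q\big(Z\cap p^{-1}(X_b)\big)$, which is
connected because $X_b$ and all the $Z_x$ are. Shrinking $B$, we may assume
that it is smooth and affine and that $f$ and $g$ are smooth.

Let $(x,y)\in X^0\times_BY^0$ and choose $x'\in Z^y$. The points $x$ and $x'$
are equivalent, so there is a sequence $x=x_1,\dots,x_k=x'$ with
$x_i,x_{i+1}\in Z^{y_i}$ for suitable $y_i$. Setting $y_k=y$ we see that
$(x,y)\in Z_k$. Hence the irreducible variety $X^0\times_BY^0$ is covered by
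the countably many closed sets $Z_k$. As $\C$ is uncountable, it lies in one of
them.
\end{proof}

Next we restrict the equivalence to the fibers. For the Iitaka fibration the
analogous statement is due to Toda \cite{To}; see also Lieblich and Olsson
\cite{LO}.

\begin{Lem}\label{lem:linear}
For every field $K\supset\C$ and every $K$-point of $B$ there is a $K$-linear
equivalence $D^b(X_K)\simeq D^b(Y_K)$.
\end{Lem}

\begin{proof}
Write $B=\Spec A$, so that $H^0(\cO_{X^0})=H^0(\cO_{Y^0})=A$. By
\eqref{eq:supp}, convolution of $\cP$ with the inverse kernel commutes with
restriction to $X^0$ and $Y^0$. Thus $\cP|_{X^0\times Y^0}$ defines an
equivalence $\Phi^0:D_{\rm qc}(X^0)\to D_{\rm qc}(Y^0)$ of $\C$-linear stable
$\infty$-categories.

An $A$-linear structure on $D_{\rm qc}(Y^0)$ is the same as a morphism of
$E_2$-algebras from $A$ to the Hochschild complex of this category
(\cite[\S4.8.5]{Lu}). The cohomology of that complex is
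$\Ext^*_{Y^0\times Y^0}(\cO_\Delta,\cO_\Delta)$, which vanishes in negative
degrees and equals $A$ in degree zero. A morphism from $A$ factors uniquely
through the truncation in degrees $\leq0$, which is the discrete algebra $A$.
So $A$-linear structures correspond to $\C$-algebra homomorphisms
$\alpha:A\to A$, and the one defined by $g$ corresponds to the identity.

Let $\alpha$ correspond to the structure transported from $X^0$ by $\Phi^0$.
Take $a\in A$, $b\in B$ and $x\in X_b$. The function $a$ acts on $\cO_x$ as the
scalar $a(b)$, hence $\alpha(a)-a(b)$ acts as zero on $\Phi^0(\cO_x)$. This
object is nonzero and supported on $Y_b$, so $\alpha(a)(b)=a(b)$. Therefore
$\alpha$ is the identity and $\Phi^0$ is $A$-linear.

As $f$ and $g$ are flat, $D_{\rm qc}(X^0)\otimes_AK\simeq D_{\rm qc}(X_K)$, and
similarly for $Y$ (\cite[Thm.~4.7]{BFN}). We conclude by base change and
passage to compact objects.
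\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Take $f$ and $g$ as in Proposition \ref{prop:base} and put $d=n-\dim B$. The
variety $W$ lies in some $Z_k$, so (1) follows from Lemma \ref{lem:chain}. For
$y\in Y_b$ we have $X_b\times\{y\}\subset W$, whence
$K_{X_b}=K_X|_{X_b}\equiv0$. Thus $f$, and by symmetry $g$, is a Calabi-Yau
fibration. Assertion (3) is Lemma \ref{lem:linear}.

For (2), choose an irreducible closed subvariety $T\subset Y$ of dimension
$n-d$ such that $T\cap Y^0$ dominates $B$. Let $V$ be a resolution of the
closure of $X^0\times_B(T\cap Y^0)$ in $W$. We get surjective morphisms
$u:V\to X$ and $v:V\to T$, and by (1)
\begin{equation}\label{eq:descent}
u^*K_X\equiv v^*(K_Y|_T).
\end{equation}
The two sides therefore have the same class in $H^2(V,\Q)$. The $(n-d+1)$-st
power of the right hand side vanishes for dimension reasons, and $u^*$ is
injective on rational cohomology.
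\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:K}]
Under either hypothesis $d=0$, so $W$ is the graph of a birational map. On a
resolution $\widetilde W$ of $W$ write
$K_{\widetilde W}=p^*K_X+E_X=q^*K_Y+E_Y$, where $E_X$ and $E_Y$ are the
relative canonical divisors. Then $E_Y-E_X\equiv0$ and
$p_*(E_Y-E_X)=p_*E_Y\geq0$, so $E_Y\geq E_X$ by the negativity lemma
(\cite[Lemma~3.39]{KM}). By symmetry $E_X=E_Y$. The equality of Hodge numbers
of $K$-equivalent manifolds is Kontsevich's theorem, see \cite{DL}.
\end{proof}

\subsection{The rationally connected quotient}

Let $N_X\subset\pi_1(X)$ be the image of $\pi_1(X_b)$. It is virtually abelian
by Remark \ref{rem:basic}. The sequence
\[
\pi_1(X_b)\to\pi_1(X^0)\to\pi_1(B)\to1
\]
is exact, and $\pi_1(X)$ is the quotient of $\pi_1(X^0)$ by the normal subgroup
generated by small loops around the divisorial components of $X\setminus X^0$.
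Hence $N_X$ is normal and
\[
\pi_1(X)/N_X=\pi_1(B)/M_X,
\]
where $M_X$ is normally generated by the images of these loops. We define $N_Y$
and $M_Y$ in the same way.

\begin{Prop}\label{prop:pi1}
The subgroups $M_X$ and $M_Y$ of $\pi_1(B)$ coincide.
\end{Prop}

\begin{proof}
Let $E$ be a divisorial component of $X\setminus X^0$. Choose a smooth locally
closed curve $C\subset X$ which meets $X\setminus X^0$ only at a general point
$c$ of $E$, and transversely. Let $\gamma\in\pi_1(B)$ be the image of a small
loop around $c$ in $C^*:=C\setminus\{c\}$. By symmetry it is enough to prove
that $\gamma\in M_Y$.

The fraction field $K\cong\C((t))$ of $\widehat{\cO}_{C,c}$ defines a $K$-point
of $B$, and $X_K$ has a rational point $s$ by construction. We have
$\chi(\cO_{X_K},\cO_s)=1$. By Theorem \ref{th:main}(3) there are
$G,G'\in D^b(Y_K)$ with $\chi(Y_K,G^\vee\otimes^L G')=1$. Applying Theorem
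\ref{th:ELW} to the cohomology sheaves of this complex, we find that the
degrees of the closed points of $Y_K$ have greatest common divisor one.

Let $\cY$ be a resolution of the closure of $Y^0\times_BC^*$ in $Y\times C$
which is an isomorphism over $C^*$, and let $\sum m_iD_i$ be its fiber over
$c$. The degree of a closed point of $Y_K$ is the intersection number of this
fiber with the closure of the point in $\cY\times_C\Spec\widehat{\cO}_{C,c}$.
Therefore $\gcd(m_i)=1$.

Now take a small disc in $\cY$ transversal to $D_i$ at a general point. Its
boundary maps to a loop in $Y^0$ which is contractible in $Y$, and whose image
in $\pi_1(B)$ is conjugate to $\gamma^{m_i}$. So $\gamma^{m_i}\in M_Y$ for all
$i$, and $\gamma\in M_Y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:mrc}, (1)--(4)]
(1) A divisor on a projective manifold is pseudoeffective if and only if its
pull-back under a surjective morphism of projective manifolds is. Applying this
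to a resolution of $W$, we see that $K_X$ is pseudoeffective if and only if
$K_Y$ is. We conclude by \cite{BDPP}.

(2) This follows from Proposition \ref{prop:pi1}.

(3) Let $Y'\to Y$ be the connected cover defined by a subgroup
$H\subset\pi_1(Y)$ of finite index, and let $Y'\dashrightarrow T$ be a dominant
map to a variety of general type. Over $Y^0$, the Stein factorization of the
map to $B$ gives a Calabi-Yau fibration of $Y'$ over a finite \'etale cover
$B'\to B$. Positive dimensional subvarieties through a very general point of
$T$ are of general type. By Remark \ref{rem:basic} the general fibers are
therefore contracted, and $B'$ dominates $T$.

The cover $B'$ is defined by the preimage in $\pi_1(B)$ of the subgroup
$HN_Y/N_Y$ of $\pi_1(B)/M_Y$. This preimage contains $M_Y=M_X$. Hence
$X^0\times_BB'$ extends to a finite \'etale cover of $X$, which dominates $T$.
The converse is symmetric.

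(4) By Theorem \ref{th:main}(2) we have $d\leq1$. If $d=0$, then $X$ and $Y$
are birational. If $d=1$, the generic fibers $X_\eta$ and $Y_\eta$ are derived
equivalent curves of genus one over $\C(B)$. By a theorem of Antieau, Krashen
and Ward \cite{AKW}, this implies $Y_\eta\cong\Pic^e(X_\eta)$ for some integer
$e$. We may assume $e>0$, after adding the degree of a suitable ample divisor.
Then $x\mapsto\cO(ex)$ defines a dominant map $X\dashrightarrow Y$, and by
symmetry there is one from $Y$ to $X$. By Remark \ref{rem:basic}, $R(X)$ and
$R(Y)$ dominate each other. Both maps are then generically finite, so they
induce injections on pluricanonical forms.
\end{proof}

\subsection{Comments on threefolds}

When $c_1(X)^{n-1}\neq0$, assertion (5) of Theorem \ref{th:mrc} follows from
(4). The next statement completes its proof.

\begin{Prop}
If $X$ is rationally connected and $n\leq3$, then $Y$ is rationally connected.
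\end{Prop}

\begin{proof}
If $d\leq1$, we have just seen that $X$ dominates $Y$. Since $K_X\not\equiv0$
we have $d<n$, so we may assume $n=3$ and $d=2$. Then $B$ is an open subset of
$\P^1$. A point of indeterminacy of $f$ or $g$ would lie on the closure of
every fiber, so both maps extend to morphisms onto $\P^1$.

In \eqref{eq:descent} the variety $T$ is now a curve. Thus
$K_X\equiv\delta X_b$ with $\delta=(K_Y\cdot T)/(Y_b\cdot T)$. By symmetry
$K_Y$ is numerically a multiple of $Y_b$, and this multiple must be $\delta$.
Since $X$ is uniruled, $\delta<0$, so $-K_Y$ is nef and not numerically trivial.

By the structure theorem of Cao and H\"oring \cite{CH}, $Y$ has a finite
\'etale cover $S\times F$, where $\omega_S$ is trivial and the Albanese map of
$F$ is a locally trivial fibration with rationally connected fibers. Derived
equivalent threefolds have the same Hodge numbers (\cite{PS}), so
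$\chi(\cO_Y)=1$, and the degree of the cover is $\chi(\cO_S)\chi(\cO_F)$. In
particular $\chi(\cO_{\mathrm{Alb}(F)})=\chi(\cO_F)\neq0$, so $F$ is rationally
connected. It has positive dimension, and $\chi(\cO_S)\neq0$, hence $S$ is a
point or a K3 surface. In the first case we are done.

In the second case we have an \'etale double cover $S\times\P^1\to Y$. The
manifold $X$ is simply connected, so $\pi_1(Y_b)\to\pi_1(Y)$ is surjective by
Proposition \ref{prop:pi1}. The preimage of $Y_b$ is thus a connected smooth
surface on which $K_{S\times\P^1}$ is numerically trivial, that is, a fiber
$S\times\{t\}$. It follows that $Y_b$ is an Enriques surface and $\delta=-2$.

As $X$ is simply connected, numerical and linear equivalence of divisors agree
on it. So $K_X\sim-2X_b$ and $\omega_{X_b}$ is trivial. The Serre functor of
$D^b(X_b)$ is then a shift, while that of $D^b(Y_b)$ is not. This contradicts
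Theorem \ref{th:main}(3).
\end{proof}

Some hypothesis is needed in Corollary \ref{cor:K} even for rationally
connected manifolds: Uehara found derived equivalent rational elliptic surfaces
which are not $K$-equivalent (\cite{U04}). On the other hand the corollary
applies to manifolds on which $K_X$ has no sign and $K_X$-trivial curves are
plentiful.

\begin{Ex}
Let $S$ be the plane blown up at sixteen general points, as in
\cite[\S3.3]{ST}. The strict transform $C$ of a general quintic through these
points is very ample and $K_S\cdot C=1$, whereas $K_S\cdot L=-3$ for the
pull-back $L$ of a line. So $3C+L$ is very ample and has canonical degree zero.
On $X=S^k$ neither $K_X$ nor $-K_X$ is pseudoeffective, and any two points are
joined by a chain of $K_X$-trivial curves. Nevertheless
\[
K_X^{2k}=\frac{(2k)!}{2^k}\,(-7)^k\neq0,
\]
so every manifold derived equivalent to $X$ is $K$-equivalent to it, and in
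particular rational.
\end{Ex}

\end{document}
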